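\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\tr}{tr}
\newcommand{\KK}{\mathrm{K}_0}
\newcommand{\Kuh}{\mathrm{K}_0^{\mathrm{uh}}}
\newcommand{\Khat}{\widehat{\mathrm{K}}_0}
\newcommand{\Khuh}{\widehat{\mathrm{K}}_0^{\mathrm{uh}}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Stack}{\mathrm{Stack}}
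\newcommand{\Chow}{\mathrm{Chow}}
\newcommand{\DM}{\mathrm{DM}_{\mathrm{gm}}}
\newcommand{\Bu}{\mathrm{A}}
\newcommand{\JJ}{\mathrm{J}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GGm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Lef}{\mathbf{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}

\title[Torsion in the Grothendieck ring in positive characteristic]
{Torsion in the Grothendieck ring of varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite abelian group embeds in the additive group of the
Grothendieck ring of varieties $\KK(\Var_k)$, for every field $k$ of positive
characteristic. This includes the finite fields, and no form of resolution of
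singularities is assumed. Together with a recent theorem in characteristic zero,
this shows that $\KK(\Var_k)$ is never torsion free. Over $\FF_p$, we also embed
class groups of imaginary quadratic fields using only the classes of elliptic
curves and of the affine line.
\end{abstract}

\maketitle

\section*{Introduction}
The Grothendieck ring $\KK(\Var_k)$ of a field $k$ has one generator $\{X\}$ for
each isomorphism class of $k$-varieties, and one relation
$\{X\} = \{Z\} + \{X \setminus Z\}$ for each closed subvariety $Z \subset X$.
Multiplication comes from the product of varieties, and $\LL$ denotes the class
of the affine line.

One of the most basic questions about this ring is whether it has additive
torsion, that is, whether $n\{X\} = n\{Y\}$ for some $n \geq 1$ forces
$\{X\} = \{Y\}$. It appears, for instance, as \cite[Question~1.2(c)]{lsz}.
In characteristic zero, it was recently answered by Becerra and Lupercio
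\cite{bl}, who build on work of Ganz to construct elements of every finite
order. Their elements are shown to be non-zero by means of Hodge theory and
Bittner's presentation \cite{bittner}, which rests on resolution of
singularities and weak factorisation. Neither is available in positive
characteristic, and point counts and $\ell$-adic Euler characteristics cannot
take their place, since they have values in torsion free groups.

The same question can be asked for several related rings. These are the
Grothendieck ring of stacks $\KK(\Stack_k)$, the completion $\Khat(\Var_k)$ used
in motivic integration, and the variants $\Kuh(\Var_k)$ and $\Khuh(\Var_k)$ in
which universally homeomorphic varieties are identified. We recall them in
Section~\ref{prel}. All of them map to $\Khuh(\Var_k)$. In this article, we
settle the question for all these rings over all fields of positive
characteristic.

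\begin{maintheorem}
\label{mainA}
Let $k$ be a field of positive characteristic. Then every finite abelian group
is isomorphic to a subgroup of the additive group of $\KK(\Var_k)$. The same
holds for every ring through which the canonical map
$\KK(\Var_k) \to \Khuh(\Var_k)$ factors.
\end{maintheorem}
\noindent
In particular, the ring $\KK(\Var_{\FF_p})$ has elements of every finite order,
including the powers of $p$. In view of \cite[Theorem~A]{bl}, there is no field
$k$ for which $\KK(\Var_k)$ is torsion free.

As in \cite{bl}, the torsion comes from ideal classes acting on abelian
varieties with complex multiplication. The use of ideal classes to distinguish
abelian varieties in the Grothendieck ring goes back to Poonen \cite{poonen}.
Our relations follow an idea of Ganz, explained in \cite[Section~2]{bl}, which is
to compare the classes of two isomorphic quasi-split tori. Ganz treats one
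family of abelian groups. Over a fixed finite field, the kernels of our
isogenies are not constant, so we need other groups as well. The formula of
R\"okaeus \cite{rokaeus} and Bergh \cite{bergh,bergh2} for the class of a
quasi-split torus allows us to treat all finite groups at once.

Two further ingredients are needed. First, we replace the Hodge theoretic
determinants of \cite[Section~4]{bl} by Steinitz classes of modules of algebraic
cycles modulo numerical equivalence. These are well defined on $\KK(\Var_k)$ by
results of Bondarko \cite{bondarko11} and Kelly \cite{kelly}, at the price of
inverting $p$. Secondly, we need examples over the prime field. In \cite{bl},
the descent to $\QQ$ uses an auxiliary elliptic curve whose conjugates are
pairwise non-isogenous. Over a finite field, conjugate curves are always
isogenous. We instead extract a root of the Frobenius of an elliptic curve, and
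use the corresponding abelian variety over $\FF_p$.

The abelian varieties obtained in this way have large dimension, and those used
in \cite{bl} have dimension at least two. A relation for dihedral groups shows
that elliptic curves already give rise to torsion, and in a very precise way.

\begin{maintheorem}
\label{mainB}
Let $E$ be an ordinary elliptic curve over $\FF_p$ whose endomorphism ring $\OO$
is a maximal order. Then there is a monic polynomial $P \in \ZZ[t]$ such that
$$
\Cl(\OO) \to \KK(\Var_{\FF_p}), \qquad
\fa \mapsto P(\LL)\bigl(\{\fa \otimes_\OO E\} - \{E\}\bigr)
$$
is an injective group homomorphism. It remains injective when composed with the
map to $\Khuh(\Var_k)$, for any field $k$ of characteristic $p$.
\end{maintheorem}
\noindent
For example, the Weil number $6 + \sqrt{-23}$ gives two elliptic curves $E$ and
$E'$ over $\FF_{59}$ for which $P(\LL)(\{E'\} - \{E\})$ has order exactly three.

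Since we invert $p$, our invariants do not see purely inseparable maps. They
therefore say nothing about the question of Nicaise and Sebag \cite{ns} whether
$\KK(\Var_k) \to \Kuh(\Var_k)$ is injective. Annala, Satriano and Sundbo
\cite{ass} have shown that it is not, assuming a weak form of resolution of
singularities.

\subsection*{Outline}
Section~\ref{prel} fixes notation. In Section~\ref{tori}, we turn isomorphisms
of permutation modules into relations in the Grothendieck ring, and we construct
the two families of such isomorphisms that we need. They are applied to
isogenies in Section~\ref{ab}. The invariant which detects our classes is
constructed in Section~\ref{mot}, and both theorems are proved in
Section~\ref{prime}. A fact about class groups of imaginary quadratic fields is
proved in Appendix~\ref{quad}.

\section{Preliminaries}
\label{prel}
A \emph{variety} is a separated scheme of finite type over a field. If $S$ is a
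$k$-variety, we let $\KK(\Var_S)$ denote the Grothendieck ring of varieties over
$S$. Forgetting the map to $S$ gives a $\ZZ[\LL]$-linear map
$\KK(\Var_S) \to \KK(\Var_k)$.

The ring $\Khat(\Var_k)$ is the completion of $\KK(\Var_k)[\LL^{-1}]$ with
respect to the subgroups spanned by the classes $\{X\}\LL^{-j}$ with
$\dim X - j \leq m$, as $m \to -\infty$. The ring $\Kuh(\Var_k)$ is the quotient
of $\KK(\Var_k)$ by the relations $\{X\} = \{Y\}$ for universal homeomorphisms
$X \to Y$, and $\Khuh(\Var_k)$ is obtained from it by localising and completing
in the same way. By \cite[Theorem~1.2]{ekedahl}, the ring $\KK(\Stack_k)$ is
obtained from $\KK(\Var_k)$ by inverting $\LL$ and all $\LL^n - 1$. Thus we have
ring homomorphisms
$$
\KK(\Var_k) \to \KK(\Stack_k) \to \Khat(\Var_k) \to \Khuh(\Var_k).
$$

Let $\OO$ be a Dedekind domain. We write its class group $\Cl(\OO)$ additively.
A \emph{lattice} is a finitely generated torsion free $\OO$-module $M$. Its
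\emph{Steinitz class} $\cl(M) \in \Cl(\OO)$ is the class of its top exterior
power. This is additive on direct sums, and a lattice is determined up to
isomorphism by its rank and its Steinitz class. For a number field $L$, we write
$\Cl(L)$ for $\Cl(\OO_L)$.

We will use Serre's tensor construction, for which we refer to
\cite[Section~1.7.4]{cco}. Let $B$ be an abelian variety over $k$, and let $L$ be
a number field of degree $2\dim B$. We say that $B$ has \emph{complex
multiplication by} $\OO_L$ if we are given a ring homomorphism
$\OO_L \to \End_k(B)$. In this case, we have an additive functor
$M \mapsto M \otimes B$ from $\OO_L$-lattices to abelian varieties over $k$ which
takes $\OO_L$ to $B$.

If $\ell$ is a prime invertible in $k$, then the Tate module $T_\ell B$ is free
of rank one over $\OO_L \otimes \ZZ_\ell$, and
$T_\ell(M \otimes B) = M \otimes_{\OO_L} T_\ell B$. In particular, the Galois
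group of $k$ acts on the latter through $(\OO_L \otimes \ZZ_\ell)^\times$. An
inclusion $M \subset M'$ whose index is invertible in $k$ induces an \'etale
isogeny $M \otimes B \to M' \otimes B$, and the $\ell$-primary part of its kernel
is
\begin{equation}
\label{kernel}
(M'/M) \otimes_{\OO_L} T_\ell B.
\end{equation}

\section{Quasi-split tori and integral relations}
\label{tori}
In this section, the field $k$ is arbitrary. Let $G$ be a finite group, and let
$\Bu(G)$ denote its Burnside ring. For a finite $G$-set $\Omega$, we define
elements $\lambda^i(\Omega) \in \Bu(G)$ by the identity
\begin{equation}
\label{lambda}
\sum_{i \geq 0} (-1)^i \lambda^i(\Omega) s^i
= \Bigl(\sum_{i \geq 0} [\Sym^i \Omega] s^i\Bigr)^{-1}
\end{equation}
in $\Bu(G)[[s]]$. Note that $\lambda^0(\Omega) = 1$ and
$\lambda^1(\Omega) = [\Omega]$.

Let $U \to S$ be a $G$-torsor of $k$-varieties. Sending a $G$-set $\Omega$ to the
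finite \'etale cover $U \times^G \Omega$ of $S$ defines a ring homomorphism
$$
\rho_U \colon \Bu(G) \to \KK(\Var_S),
$$
which takes $[G/H]$ to $\{U/H\}$. Let $T_\Omega$ be the Weil restriction of
$\GGm$ along $U \times^G \Omega \to S$. This is the torus over $S$ whose
character lattice is the permutation module $\ZZ[\Omega]$.

\begin{prop}[R\"okaeus, Bergh]
\label{torus-class}
If $\Omega$ has $n$ elements, then
$$
\{T_\Omega\} = \sum_{i=0}^n (-1)^i \rho_U(\lambda^i(\Omega))\, \LL^{n-i}
$$
in $\KK(\Var_S)$.
\end{prop}
\noindent
Over a field, this is due to R\"okaeus \cite{rokaeus}. The general case is the
pull-back, along the classifying map $S \to \mathrm{B}G$, of the formula for the
universal quasi-split torus in \cite[Proposition~3.2]{bergh} and \cite{bergh2}.

The left hand side of the formula depends only on the module $\ZZ[\Omega]$,
whereas the right hand side depends on the set $\Omega$. This is the source of
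our relations.

\begin{definition}
An \emph{integral relation} for $G$ is an element of $\Bu(G)$ of the form
$[\Omega] - [\Omega']$, where $\ZZ[\Omega] \cong \ZZ[\Omega']$ as $G$-modules.
The integral relations form an ideal in $\Bu(G)$, which we denote by $\JJ(G)$.
\end{definition}

The next proposition extends the relation of Ganz \cite[Proposition~2.3]{bl} to
all integral relations for all finite groups.

\begin{prop}
\label{monic}
For each finite group $G$, there is a monic polynomial $P_G \in \ZZ[t]$ such that
$P_G(\LL)\rho_U(r) = 0$ for every $G$-torsor $U \to S$ and every $r \in \JJ(G)$.
\end{prop}
\begin{proof}
Assume that $\ZZ[\Omega] \cong \ZZ[\Omega']$. Since $\ZZ[\Sym^i\Omega]$ is the
$i$-th symmetric power of the module $\ZZ[\Omega]$, we have
$[\Sym^i\Omega] \equiv [\Sym^i\Omega']$ modulo $\JJ(G)$ for all $i$. Hence
$\lambda^i(\Omega) - \lambda^i(\Omega')$ lies in $\JJ(G)$ for all $i$, by
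\eqref{lambda}. The tori $T_\Omega$ and $T_{\Omega'}$ are isomorphic, so
Proposition~\ref{torus-class} gives
\begin{equation}
\label{leading}
\LL^{n-1}\rho_U([\Omega] - [\Omega'])
= \sum_{i=2}^n (-1)^i \LL^{n-i}
\rho_U\bigl(\lambda^i(\Omega) - \lambda^i(\Omega')\bigr),
\end{equation}
where $n = |\Omega| = |\Omega'|$.

Let $r_1, \ldots, r_m$ be a basis for the abelian group $\JJ(G)$. We apply
\eqref{leading} to each $r_j$, and expand the right hand side in the basis. This
gives relations
$$
\LL^{e_j}\rho_U(r_j) = \sum_{l=1}^m c_{jl}(\LL)\rho_U(r_l),
$$
where the polynomials $c_{jl} \in \ZZ[t]$ have degree less than $e_j$ and do not
depend on $U$. Let $P_G$ be the determinant of the matrix
$(t^{e_j}\delta_{jl} - c_{jl})$. It is monic of degree $e_1 + \cdots + e_m$, and
$P_G(\LL)$ annihilates each $\rho_U(r_j)$ by Cramer's rule.
\end{proof}

\subsection{Two families of integral relations}
If a bounded complex of $G$-modules is contractible, then the sum of its even
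terms is isomorphic to the sum of its odd terms. So if its terms are permutation
modules $\ZZ[\Omega_j]$, then $\sum_j (-1)^j[\Omega_j]$ is an integral relation.

Our groups will be semi-direct products $V \rtimes \Gamma$ with $V$ abelian. If
$W \subset V$ is a $\Gamma$-stable subgroup, then $V \rtimes \Gamma$ acts on
$V/W$ by affine transformations, and the origin has stabiliser
$W \rtimes \Gamma$. When $V = V_1 \times V_2$, we view each $V_i$ as a quotient
of $V$.

For trivial $\Gamma$, the first relation is due to Ganz \cite[Lemma~2.1]{bl}.

\begin{lemma}
\label{planes}
Let $\ell_1 \neq \ell_2$ be primes, and let $\Gamma$ be a finite group acting on
the planes $V_i = \FF_{\ell_i}^2$ by scalars. Put
$G = (V_1 \times V_2) \rtimes \Gamma$ and
$$
r_i = [V_i] - \sum_{W} [V_i/W] + \ell_i,
$$
where $W$ runs over the $\ell_i + 1$ lines through the origin in $V_i$. Then
$r_1r_2 \in \JJ(G)$.
\end{lemma}
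\begin{proof}
Let $R = \ZZ[1/\ell_i]$. For a subgroup $W \subset V_i$, let $e_W \in R[V_i]$ be
the average of its elements. Multiplication by $e_W$ is $G$-equivariant, with
image isomorphic to $R[V_i/W]$. The element $e_{V_i}$ and the elements
$e_W - e_{V_i}$, for the lines $W$, are orthogonal idempotents with sum $1$.
Hence
$$
R[V_i] \oplus R^{\ell_i} \cong \bigoplus_W R[V_i/W]
$$
as $G$-modules. We clear denominators in this isomorphism and in its inverse.
This gives a two-term complex $K_i$ of permutation modules over $\ZZ$, with Euler
characteristic $r_i$, on which a power of $\ell_i$ is equivariantly
null-homotopic. Since $\ell_1$ and $\ell_2$ are coprime, the complex
$K_1 \otimes K_2$ is contractible. Its Euler characteristic is $r_1r_2$.
\end{proof}

The second relation concerns dihedral groups. We will use a classical fact, due
to Legendre: if $\ell_1 \neq \ell_2$ are primes congruent to $3$ modulo $4$, then
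there are integers $a_1, a_2$ with
\begin{equation}
\label{pell}
a_1^2\ell_1 - a_2^2\ell_2 = \pm 1.
\end{equation}
Indeed, let $(u, v)$ be the least positive solution to
$u^2 - \ell_1\ell_2v^2 = 1$. Then $u$ is odd, and we may write $(u+1)/2 = ax^2$
and $(u-1)/2 = by^2$ with $ab = \ell_1\ell_2$. We have $ax^2 - by^2 = 1$. The case
$a = 1$ contradicts minimality, and the case $b = 1$ is impossible since $-1$ is
not a square modulo $\ell_1$.

\begin{lemma}
\label{dihedral}
Let $\ell_1 \neq \ell_2$ be primes congruent to $3$ modulo $4$, and let $\Gamma$
be a finite group acting on $C_i = \FF_{\ell_i}$ through multiplication by
squares. Put
$G = (C_1 \times C_2) \rtimes (\Gamma \times \langle\iota\rangle)$, where $\iota$
has order two and acts by $-1$. Let $D = G/G^+$, where
$G^+ = (C_1 \times C_2) \rtimes \Gamma$. Then
$$
([D] - 2)([C_1] - 1)([C_2] - 1) \in \JJ(G).
$$
\end{lemma}
\begin{proof}
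Let $K_i$ be the complex $\ZZ[C_i] \to \ZZ$ given by the augmentation, and put
$K = K_1 \otimes K_2$. It is enough to construct a $G$-equivariant homotopy
equivalence $K \oplus K \to K \otimes \ZZ[D]$, since its cone is then
contractible.

The commutative ring $\ZZ[C_1 \times C_2] \subset \ZZ[G]$ acts on $K$ by chain
maps. In $\ZZ[C_i]$, let $N_i$ be the sum of all group elements, let $\omega_i$
be the sum of the non-zero squares, and let $\bar\omega_i$ be the sum of the
non-squares. These three elements commute with $G^+$, and conjugation by $\iota$
interchanges $\omega_i$ and $\bar\omega_i$. The Gauss sum
$g_i = \omega_i - \bar\omega_i$ satisfies
$$
g_i^2 = N_i - \ell_i.
$$
The map $\ZZ \to \ZZ[C_i]$ taking $1$ to $N_i$ is a $G$-equivariant null-homotopy
for the action of $N_i$ on $K_i$. It induces such null-homotopies on $K$ and on
$K \otimes \ZZ[D]$.

Choose $a_1, a_2$ as in \eqref{pell}, and put
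$$
\omega = a_1\omega_1 + a_2\omega_2, \qquad
\bar\omega = a_1\bar\omega_1 + a_2\bar\omega_2, \qquad
\eta = a_1g_1 - a_2g_2.
$$
We write the elements of $K \otimes \ZZ[D]$ as pairs $\langle x, y\rangle$, on
which $G^+$ acts componentwise and
$\iota\langle x, y\rangle = \langle \iota y, \iota x\rangle$. Define chain maps
$\varphi \colon K \oplus K \to K \otimes \ZZ[D]$ and
$\psi \colon K \otimes \ZZ[D] \to K \oplus K$ by
$$
\varphi(u, v) = \langle u + \omega v,\ u + \bar\omega v\rangle, \qquad
\psi\langle x, y\rangle = \bigl(\eta(\bar\omega x - \omega y),\ \eta(y - x)\bigr).
$$
They commute with $G^+$. They also commute with $\iota$, because
$\iota\omega = \bar\omega\iota$ and $\iota\eta = -\eta\iota$. Both compositions
are multiplication by
$$
\eta(\bar\omega - \omega) = a_2^2g_2^2 - a_1^2g_1^2
= \pm 1 + a_2^2N_2 - a_1^2N_1,
$$
which is equivariantly homotopic to $\pm 1$. Hence $\varphi$ is a homotopy
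equivalence.
\end{proof}

\section{Classes of isogenous abelian varieties}
\label{ab}
Let $A$ be an abelian variety over a field $k$, and let $V \subset A$ be a finite
\'etale subgroup. Let $k'/k$ be the splitting field of $V$, with Galois group
$\Gamma$, and identify $V$ with the $\Gamma$-module $V(k')$. Then
$A_{k'} \to A/V$ is a torsor for $V \rtimes \Gamma$. If $W \subset V$ is a
$\Gamma$-stable subgroup, the cover associated to the set $V/W$ is
$A/W \to A/V$. We apply the results of the previous section to torsors of this
kind.

The first application follows the argument for complex abelian surfaces in
\cite[Section~3]{bl}. The point is that we do not need to enlarge the base field.

\begin{prop}
\label{finite-order}
Let $B$ be an abelian variety over $k$ with complex multiplication by $\OO_L$,
and let $\fa$ be a non-zero ideal of $\OO_L$. Then there is a monic polynomial
$P \in \ZZ[t]$ such that
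$$
P(\LL)\bigl(\{B \times (\fa \otimes B)\} - \{B \times B\}\bigr)
$$
has finite order in $\KK(\Var_k)$.
\end{prop}
\begin{proof}
Define $f \colon \Cl(L) \to \KK(\Var_k)$ by $f(\cl(M)) = \{M \otimes B\}$, for
lattices $M$ of rank two. Let $s$ be the translation operator given by
$(sf)(c) = f(c + \cl(\fa))$. By Chebotarev's theorem, the class $-\cl(\fa)$
contains prime ideals $\fl_1$ and $\fl_2$ whose norms $\ell_1$ and $\ell_2$ are
distinct primes invertible in $k$.

Fix a lattice $M$ of rank two, and put $A = M \otimes B$. Let $V_i$ be the kernel
of $A \to \fl_i^{-1}M \otimes B$. By \eqref{kernel}, it is a plane over
$\FF_{\ell_i}$ on which the Galois group acts by scalars. Moreover, each subgroup
$W = W_1 \times W_2$ of $V_1 \times V_2$ is the kernel of $A \to M' \otimes B$ for
a lattice $M'$ between $M$ and $(\fl_1\fl_2)^{-1}M$. If $d_i = \dim W_i$, then
$M'/M \cong (\OO_L/\fl_1)^{d_1} \oplus (\OO_L/\fl_2)^{d_2}$. Hence
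$\cl(M') = \cl(M) + (d_1 + d_2)\cl(\fa)$, which means that
$$
\{A/W\} = (s^{d_1 + d_2}f)(\cl(M)).
$$
Now we apply Proposition~\ref{monic} to the relation from Lemma~\ref{planes}, for
each of the finitely many isomorphism classes of $M$. Since
$1 - (\ell + 1)s + \ell s^2 = (1 - s)(1 - \ell s)$, we get a monic polynomial $P$
such that
$$
P(\LL)\,(1 - s)^2(1 - \ell_1s)(1 - \ell_2s)f = 0.
$$
We also have $(s^h - 1)f = 0$, where $h$ is the class number of $L$. The greatest
common divisor of $s^h - 1$ and $(1 - s)^2(1 - \ell_1s)(1 - \ell_2s)$ in $\QQ[s]$
is $s - 1$. Hence the ideal which they generate in $\ZZ[s]$ contains $m(s - 1)$
for some integer $m \geq 1$. It follows that $mP(\LL)(s - 1)f = 0$, and we
conclude by evaluating at the trivial class.
\end{proof}

For elliptic curves, the dihedral relation gives a sharper result.

\begin{prop}
\label{parallelogram}
Let $E$ be an elliptic curve over a perfect field $k$. Let $C_1, C_2 \subset E$
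be \'etale subgroups whose orders are distinct primes congruent to $3$ modulo
$4$, and assume that the Galois group of $k$ acts on each $C_i$ through
multiplication by squares. Put $C = C_1 \times C_2$. Then there is a monic
polynomial $P \in \ZZ[t]$ such that
$$
P(\LL)\bigl(\{E\} - \{E/C_1\} - \{E/C_2\} + \{E/C\}\bigr) = 0
$$
in $\KK(\Var_k)$.
\end{prop}
\begin{proof}
Let $k'$ be the splitting field of $C$. Its Galois group $\Gamma$ has odd order.
The group $G$ from Lemma~\ref{dihedral} acts on $E_{k'}$, with $\iota$ acting by
$-1$. Let $Z$ be the reduced $2$-torsion subscheme of $E/C$, and let
$U \subset E_{k'}$ be the preimage of the complement of $Z$. Then $G$ acts freely
on $U$, so $U \to U/G$ is a $G$-torsor.

Let $W$ be one of the groups $0$, $C_1$, $C_2$ and $C$. Since $C$ has odd order,
the preimage of $Z$ in $E/W$ is isomorphic to $Z \times C/W$, with $-1$ acting on
the second factor only. The quotient of $E/W$ by $\pm 1$ is $\PP^1$. Hence the
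images of $\rho_U([D \times C/W])$ and $\rho_U([C/W])$ in $\KK(\Var_k)$ are
$$
\{E/W\} - \{Z\}\{C/W\} \qquad \text{and} \qquad
\{\PP^1\} - \{Z\}\{(C/W)/\pm 1\}
$$
respectively. As $\Gamma$ has odd order, no $\Gamma$-orbit in $C/W$ contains both
$v$ and $-v$ for $v \neq 0$. Therefore $\{C/W\} = 2\{(C/W)/\pm 1\} - 1$, and the
image of $([D] - 2)[C/W]$ is
$$
\{E/W\} - 2\{\PP^1\} + \{Z\}.
$$
The last two terms do not depend on $W$, so they cancel in the alternating sum
over the four choices of $W$. The result now follows from Lemma~\ref{dihedral}
and Proposition~\ref{monic}.
\end{proof}

\section{Steinitz classes of motives}
\label{mot}
From now on, we let $k$ be a field of characteristic $p > 0$, with algebraic
closure $\bar k$. Let $\Chow$ denote the category of covariant Chow motives over
$\bar k$ with coefficients in $\ZZ[1/p]$. We write $h(X)$ for the motive of a
smooth projective variety $X$ and $\Lef$ for the Lefschetz motive, so that
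$h(\PP^1) = \mathbf{1} \oplus \Lef$. If $X$ has pure dimension $d$, then
\begin{equation}
\label{homs}
\Hom(h(X) \otimes \Lef^i, h(Y)) = \mathrm{CH}_{d+i}(X \times Y)[1/p].
\end{equation}
The group $\KK(\Chow)$ is formed with respect to direct sums. The following
analogue of the Euler characteristic of Gillet and Soul\'e \cite{gs} is known. It
depends on Gabber's alterations, but not on resolution of singularities.

\begin{prop}[Bondarko, Kelly]
\label{euler}
There is an additive map $\chi \colon \KK(\Var_{\bar k}) \to \KK(\Chow)$ with the
following properties.
\begin{enumerate}
\item[a)] We have $\chi\{X\} = [h(X)]$ for $X$ smooth and projective, and
$\chi(\LL x) = [\Lef]\chi(x)$ for all $x$.
\item[b)] If $\dim X \leq m$, then $\chi\{X\}$ is a linear combination of classes
of direct summands of motives $h(Y)$ with $\dim Y \leq m$.
\item[c)] If $X \to Y$ is a universal homeomorphism, then $\chi\{X\} = \chi\{Y\}$.
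\end{enumerate}
\end{prop}
\begin{proof}
Let $\DM$ be Voevodsky's category of geometric motives over $\bar k$ with
coefficients in $\ZZ[1/p]$. By \cite{bondarko11}, it has a bounded weight
structure with heart $\Chow$, and $\KK(\Chow) \to \KK(\DM)$ is an isomorphism. By
\cite[Chapter~5]{kelly}, each variety $X$ has a motive with compact support
$M^c(X)$ in $\DM$. These motives fit into localisation triangles, agree with
$M(X)$ for proper $X$, and satisfy
$M^c(X \times \mathbb{A}^1) \cong M^c(X) \otimes \Lef$. Hence
$\chi\{X\} = [M^c(X)]$ is well defined and satisfies a). By the same reference,
\begin{equation}
\label{duality}
M^c(X) \cong M(X)^\vee \otimes \Lef^m
\end{equation}
if $X$ is smooth of pure dimension $m$.

For b), we may stratify $X$ and assume that it is smooth of pure dimension $m$.
By \cite[Theorem~2.2.1]{bondarko11}, the motive $M(X)$ lies in the thick
subcategory generated by the motives $h(Y)$ with $\dim Y \leq m$. The direct
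summands of these motives form the heart of a bounded weight structure on this
subcategory, so they generate its Grothendieck group
\cite[Sections~4.3, 5.2 and~5.3]{bondarko10}. We conclude by \eqref{duality},
since $h(Y)^\vee \otimes \Lef^m$ is a summand of $h(Y \times \PP^{m - \dim Y})$
for connected $Y$.

For c), we may stratify $Y$ and assume that $X \to Y$ is a finite purely
inseparable map, of degree $p^e$, between smooth connected varieties. Its
transposed graph is a finite correspondence, and both compositions with the graph
equal $p^e$. Hence $M(X) \cong M(Y)$, and we use \eqref{duality} again.
\end{proof}

We write $\Hom_{\mathrm{num}}$ for morphisms in $\Chow$ modulo numerical
equivalence. These groups are free $\ZZ[1/p]$-modules of finite rank
\cite[Example~19.1.4]{fulton}. For an elliptic curve $E$ over $\bar k$, we let
$h_1(E)$ be the summand of $h(E)$ cut out by the projector
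$\pi_1 = [\Delta] - [0 \times E] - [E \times 0]$.

\begin{lemma}
\label{albanese}
Let $A$ be an abelian variety over $\bar k$. The action of correspondences on
Albanese varieties induces an isomorphism
$$
\Hom_{\mathrm{num}}(h_1(E), h(A)) \cong \Hom(E, A)[1/p].
$$
\end{lemma}
\begin{proof}
A morphism $h_1(E) \to h(A)$ is a $1$-cycle $\gamma$ on $E \times A$ with
$\gamma \circ \pi_1 = \gamma$. Denote the induced element of $\Hom(E, A)[1/p]$ by
$\gamma_*$. Every element arises in this way, as we see by composing graphs with
$\pi_1$. It remains to prove that $\gamma$ is numerically trivial if and only if
$\gamma_* = 0$.

The Picard group of $E \times A$ is generated by pull-backs from the two factors
and by the graphs of homomorphisms $\psi \colon A \to E$. The projector $\pi_1$
kills the fundamental class of $E$ and takes points to cycles of degree zero.
Hence $\gamma$ has intersection number zero with the pull-backs. By the trace
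formula on $E$, its intersection number with the graph of $\psi$ is
$-\tr(\psi \circ \gamma_*)$. This vanishes if $\gamma_* = 0$. If
$\gamma_* \neq 0$, then Poincar\'e reducibility gives a $\psi$ for which
$\psi \circ \gamma_*$ is a non-zero integer, and then the trace is non-zero.
\end{proof}

Now assume that $\OO = \End(E)$ is the maximal order in an imaginary quadratic
field, and put
$$
\mathcal{C}_E = \Cl(\OO[1/p]).
$$
This is the quotient of $\Cl(\OO)$ by the classes of the primes above $p$. Let
$\mathcal{C}_E((t^{-1}))$ be the group of formal series $\sum_{i \leq m} c_it^i$
with coefficients in $\mathcal{C}_E$. It is a $\ZZ[t, t^{-1}]$-module. By looking
at the leading coefficient, we see that every monic polynomial acts injectively
on it.

\begin{prop}
\label{steinitz}
There is an additive map
$\St_E \colon \Khuh(\Var_k) \to \mathcal{C}_E((t^{-1}))$ such that
$\St_E(\LL x) = t\St_E(x)$ for all $x$, and such that the constant term of
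$\St_E\{A\}$ is the Steinitz class of $\Hom(E, A_{\bar k})[1/p]$ for every abelian
variety $A$ over $k$.
\end{prop}
\begin{proof}
By Lemma~\ref{albanese}, applied to $A = E$, the numerical endomorphism ring of
$h_1(E)$ is $\OO[1/p]$. So for each motive $N$ and each integer $i$, the group
$\Hom_{\mathrm{num}}(h_1(E) \otimes \Lef^i, N)$ is a lattice over $\OO[1/p]$.
Consider the sum
$$
\sum_{i \in \ZZ}
\cl\bigl(\Hom_{\mathrm{num}}(h_1(E) \otimes \Lef^i, N)\bigr)\, t^i,
$$
which is finite by \eqref{homs}. It is additive in $N$, and it is multiplied by
$t$ when $N$ is tensored with $\Lef$. By composing with $\chi$ and with base
change to $\bar k$, we get a map
$\KK(\Var_k) \to \mathcal{C}_E[t, t^{-1}]$. It has the two stated properties by
Proposition~\ref{euler}a) and Lemma~\ref{albanese}.

By Proposition~\ref{euler}c), it induces a map on $\Kuh(\Var_k)[\LL^{-1}]$. If
$N$ is a summand of $h(Y)$, then the terms with $i > \dim Y$ vanish by
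\eqref{homs}. Hence Proposition~\ref{euler}b) shows that the image of
$\{X\}\LL^{-j}$ has degree at most $\dim X - j$. It follows that the map extends
to the completion.
\end{proof}

\section{Torsion classes over the prime field}
\label{prime}
All our classes will be defined over $\FF_p$. We apply $\St_E$ to an element of
$\KK(\Var_{\FF_p})$ by first mapping it to $\Khuh(\Var_k)$.

\subsection{Elliptic curves}
\begin{proof}[Proof of Theorem~\ref{mainB}]
Let $K$ be the fraction field of $\OO$, and let $\pi \in \OO$ be the Frobenius of
$E$. Since $E$ is ordinary, we have $\End(E_{\bar k}) = \OO$, and $p = \pi\bar\pi$
splits into two principal primes. Hence $\mathcal{C}_E = \Cl(\OO)$. We may assume
that this group is non-trivial. Then $K \neq \QQ(i)$. We also have $p \neq 2$,
since $p = 2$ would give $K = \QQ(\sqrt{-7})$.

Call a prime $\fl$ of $\OO$ \emph{admissible} if its norm is a prime
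$\ell \neq p$ with $\ell \equiv 3 \pmod 4$, and $\pi$ is a square modulo $\fl$.
Let $\Sigma$ be the set of classes which contain infinitely many admissible
primes. We claim that $\Sigma$ generates $\Cl(\OO)$.

Let $H$ be the Hilbert class field of $K$. The prime $(\pi)$ is unramified in
$H(i)$ and ramified in $K(\sqrt\pi)$, so $\sqrt\pi \notin H(i)$. Thus each
$\sigma \in \Gal(H(i)/K)$ with $\sigma(i) = -i$ extends to an automorphism of
$H(i, \sqrt\pi)$ which fixes $\sqrt\pi$. By Chebotarev's theorem, the class
corresponding to $\sigma|_H$ lies in $\Sigma$. These elements $\sigma$ form the
complement of a subgroup of index two, so they generate $\Gal(H(i)/K)$. This
proves the claim.

Define $f \colon \Cl(\OO) \to \KK(\Var_{\FF_p})$ by
$f(\cl(\fa)) = \{\fa \otimes E\}$. Given $c_1, c_2 \in \Sigma$, possibly equal,
choose admissible primes $\fl_i$ in $c_i$ with distinct norms. By
\eqref{kernel}, the kernel $C_i$ of
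$\fa \otimes E \to \fl_i^{-1}\fa \otimes E$ has prime order, and Frobenius acts on
it by $\pi$ modulo $\fl_i$. Hence Proposition~\ref{parallelogram} applies to
$\fa \otimes E$. By multiplying finitely many monic polynomials, we get a monic
$P$ such that
$$
P(\LL)\bigl(f(c) - f(c - c_1) - f(c - c_2) + f(c - c_1 - c_2)\bigr) = 0
$$
for all $c \in \Cl(\OO)$ and all $c_1, c_2 \in \Sigma$.

Let the group ring of $\Cl(\OO)$ act on functions by translation. Since $\Sigma$
generates the group, the elements $1 - [-c_1]$ with $c_1 \in \Sigma$ generate the
augmentation ideal. Hence the square of this ideal annihilates $P(\LL)f$. This
says precisely that $c \mapsto P(\LL)(f(c) - f(0))$ is a homomorphism.

Finally, assume that $P(\LL)(f(c) - f(0))$ vanishes in $\Khuh(\Var_k)$. Since $P$
is monic, we get $\St_E(f(c) - f(0)) = 0$. But
$\Hom(E_{\bar k}, \fa \otimes E_{\bar k}) \cong \fa$, so the constant term of this
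series is $c$. Hence $c = 0$.
\end{proof}

\subsection{Roots of Frobenius}
There are only finitely many elliptic curves over $\FF_p$, so
Theorem~\ref{mainB} gives only finitely many groups. To get more, we descend
powers of elliptic curves over larger fields to $\FF_p$, up to isogeny.

\begin{prop}
\label{descent}
Let $K$ be an imaginary quadratic field in which $p$ splits, and whose only roots
of unity are $\pm 1$. Then there are an elliptic curve $E$ over $\bar k$ with
$\End(E) = \OO_K$, a number field $L$, and an abelian variety $B$ over $\FF_p$
with complex multiplication by $\OO_L$, which have the following properties.
\begin{enumerate}
\item[a)] The variety $B_{\bar k}$ is isogenous to a power of $E$.
\item[b)] For each $c \in 4\,\mathcal{C}_E$, there is a non-zero ideal $\fa$ of
$\OO_L$ such that
$$
\St_E\bigl(\{B \times (\fa \otimes B)\} - \{B \times B\}\bigr)
$$
has constant term $c$.
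\end{enumerate}
\end{prop}
\begin{proof}
Write $p\OO_K = \fp\bar\fp$, and choose $r \geq 1$ such that $\fp^r = (\pi)$ is
principal. Then $\pi\bar\pi = p^r$, and every positive power of $\pi$ generates
$K$. Let $\theta$ be an $r$-th root of $\pi$, and put $L = \QQ(\theta)$. This
field contains $K$, and $\theta$ is a Weil $p$-number.

The field $L$ has no real places, and $v(\theta)/v(p)$ is $0$ or $1$ at each
place $v$ above $p$. By Honda--Tate theory \cite{tate}, there is therefore an
abelian variety $B$ over $\FF_p$ with Frobenius $\theta$, endomorphism algebra
$L$ and dimension $g = [L : K]$. In the same way, there is an elliptic curve
$E_0$ over $\FF_{p^r}$ with Frobenius $\pi$. By \cite[Theorem~3.13]{waterhouse},
we may choose them in their isogeny classes so that $\End(B) = \OO_L$ and
$\End(E_0) = \OO_K$. The curve $E_0$ is ordinary, so $E = (E_0)_{\bar k}$ also has
endomorphism ring $\OO_K$. Over $\FF_{p^r}$, the Frobenius endomorphisms of $B$
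and $E_0^g$ have the same characteristic polynomial. Hence a) follows from Tate's
isogeny theorem.

The group $\Lambda = \Hom(E, B_{\bar k})$ has rank $2g$ over $\ZZ$, so it is an
$\OO_L$-lattice of rank one. The ring $\OO_K$ acts on it in two ways, through $E$
and through $\OO_L$. These actions agree. Indeed, each $\varphi \in \Lambda$ is
defined over some finite field $\FF_{p^{rm}}$. Then
$\theta^{rm} \circ \varphi = \varphi \circ \pi^m$, and $\theta^{rm} = \pi^m$
generates $K$.

For a non-zero ideal $\fa \subset \OO_L$, we have
$\Hom(E, \fa \otimes B_{\bar k}) \cong \fa\Lambda$ and
$\Lambda/\fa\Lambda \cong \OO_L/\fa$. Hence the Steinitz classes of $\fa\Lambda$
and $\Lambda$ over $\OO_K$ differ by the class of the norm $N_{L/K}(\fa)$. By
Proposition~\ref{steinitz}, the constant term in b) is the image of
$N_{L/K}(\fa)$ in $\mathcal{C}_E$. It is therefore enough to prove that the
cokernel of $N_{L/K} \colon \Cl(L) \to \Cl(K)$ is killed by $4$.

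By class field theory, this cokernel is $\Gal(L'/K)$, where $L'$ is the
intersection of $L$ with the Hilbert class field of $K$. Put
$L'' = L' \cap K(\mu_r)$. Complex conjugation acts on $\Cl(K)$ by $-1$. It acts
trivially on the quotient $\Gal(L''/K)$, since $L''$ is abelian over $\QQ$. Hence
$\Gal(L''/K)$ is killed by $2$.

The group $\Gal(L'/L'')$ is a quotient of $\Gal(K(\mu_r, \theta)/K(\mu_r))$. By
Kummer theory, the latter is isomorphic to $\mu_e$ as a module for
$\Gal(K(\mu_r)/K)$, for some $e$ dividing $r$. Since $L'/K$ is abelian, the group
$\Gal(L'/L'')$ is in fact a quotient of the coinvariants of $\mu_e$. As $\mu_e$ is
cyclic, these have the same order as the invariants $\mu_e(K)$, which is at most
$2$. Hence $\Gal(L'/K)$ is killed by $4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainA}]
Write the given group as $\ZZ/n_1 \oplus \cdots \oplus \ZZ/n_m$, where $n_j$ is a
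power of a prime $q_j$. Put $N_j = q_j^2n_j$. By Proposition~\ref{yamamoto}, there
are imaginary quadratic fields $K_1, \ldots, K_m$, in which $2$ and $p$ split,
such that $\Cl(K_j)$ contains $(\ZZ/N_j)^2$. We can make them distinct by
choosing, for each $i < j$, a prime which is inert in $K_i$, and requiring it to
split in $K_j$. Since $2$ splits, their only roots of unity are $\pm 1$. Let
$E_j$ and $B_j$ be given by Proposition~\ref{descent} for the field $K_j$.

The two primes above $p$ have opposite classes, so $\mathcal{C}_{E_j}$ is the
quotient of $\Cl(K_j)$ by a cyclic subgroup. A cyclic subgroup of $(\ZZ/N_j)^2$
lies in a cyclic direct summand. Hence $\mathcal{C}_{E_j}$ has an element of
order $N_j$, and $4\,\mathcal{C}_{E_j}$ has an element $c_j$ of order $n_j$.
Choose an ideal $\fa_j$ for $c_j$ as in Proposition~\ref{descent}b), and put
$$
y_j = \{B_j \times (\fa_j \otimes B_j)\} - \{B_j \times B_j\}
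\in \KK(\Var_{\FF_p}).
$$
The constant term of $\St_{E_i}(y_j)$ is $c_j$ if $i = j$. It is zero if
$i \neq j$, because $E_i$ is not isogenous to $E_j$ and therefore has no non-zero
homomorphisms to the abelian varieties occurring in $y_j$.

By Proposition~\ref{finite-order}, there is a monic polynomial $P$ such that all
the elements $x_j = P(\LL)y_j$ have finite order. Let $R$ be a ring through which
$\KK(\Var_k) \to \Khuh(\Var_k)$ factors, for instance $\KK(\Var_k)$ itself. The
images of the $x_j$ generate a finite subgroup $T$ of $R$.

Assume that $\sum_j a_jx_j$ vanishes in $R$, for some integers $a_j$. Then
$P(t)\St_{E_i}(\sum_j a_jy_j) = 0$ for each $i$. Since $P$ is monic, we get
$\St_{E_i}(\sum_j a_jy_j) = 0$, and the constant term gives $a_ic_i = 0$. So $n_i$
divides $a_i$ for each $i$. This shows that $T$ maps onto
$\ZZ/n_1 \oplus \cdots \oplus \ZZ/n_m$. Every quotient of a finite abelian group
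is isomorphic to one of its subgroups, and the theorem follows.
\end{proof}

\begin{remark}
It follows formally that each of these rings contains every countable direct sum
of finite cyclic groups. Indeed, let $T$ be a finite subgroup of rank $d$, and let
$n$ be a prime power. A subgroup isomorphic to $(\ZZ/n)^{d+1}$ contains a cyclic
subgroup of order $n$ which meets $T$ trivially, so the summands can be chosen
one at a time.
\end{remark}

\appendix
\section{Class groups of imaginary quadratic fields}
\label{quad}
Imaginary quadratic fields whose class groups contain $(\ZZ/N)^2$ were
constructed by Yamamoto \cite{yamamoto}. We need such fields with prescribed
splitting, and we include a proof by his method.

\begin{prop}
\label{yamamoto}
Let $N > 1$ be a power of a prime $q$, and let $\Sigma$ be a finite set of
primes. Then there is an imaginary quadratic field $K$ in which all primes in
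$\Sigma$ split, and whose class group contains $(\ZZ/N)^2$.
\end{prop}
\begin{proof}
We may assume that $\Sigma$ contains $2$ and $3$. The integer $2^N - 1$ is
positive and is not a $q$-th power, so it is not a $q$-th power in
$\QQ(\mu_{2q})$. By Chebotarev's theorem, there are distinct primes
$s_1, s_2 \notin \Sigma$, congruent to $1$ modulo $2q$, modulo which $2^N - 1$ is
not a $q$-th power.

\emph{The choice of parameters.}
Choose a triple of integers $(a_0, b_0, c_0)$ which is congruent to $(0, 0, 1)$
modulo each prime in $\Sigma$, to $(2, 0, 1)$ modulo $s_1$ and to $(2, 1, 0)$
modulo $s_2$. We arrange that its three differences have distinct absolute
values. Put $(a, b, c) = (a_0 + z, b_0 + z, c_0 + z)$, where the integer $z$ is
divisible by all primes in $\Sigma \cup \{s_1, s_2\}$. We want
\begin{equation}
\label{coprime}
\gcd(a, b^N - c^N) = \gcd(b, a^N - c^N) = \gcd(c, a^N - b^N) = 1.
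\end{equation}
By the congruences, no prime in $\Sigma \cup \{s_1, s_2\}$ divides any of these
three numbers. The first of them divides the non-zero integer
$(b_0 - a_0)^N - (c_0 - a_0)^N$, and similarly for the other two. So only finitely
many further primes $s$ need attention. For each of them we have $s \geq 5$, so we
can choose $z$ modulo $s$ such that $s \nmid abc$. Hence \eqref{coprime} holds for
all $z$ in an arithmetic progression.

\emph{The field.}
Put $x = a^N + b^N - c^N$ and $x' = a^N - b^N + c^N$, and let
$$
d = x^2 - 4(ab)^N = x'^2 - 4(ac)^N.
$$
As a polynomial in $z$, this has leading term $-3z^{2N}$. We choose $z$ so large
that $d < 0$, and put $K = \QQ(\sqrt d)$. For $s \in \Sigma$, we have $s \nmid x$
and $d \equiv x^2 \pmod{4s}$, so $s$ splits in $K$. In particular, the prime $2$
splits, and the only units of $\OO_K$ are $\pm 1$.

\emph{The ideal classes.}
The algebraic integer $\alpha = (x + \sqrt d)/2$ has trace $x$ and norm $(ab)^N$,
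and these are coprime by \eqref{coprime}. Hence $\alpha$ is coprime to its
conjugate, and $(\alpha) = \fa^N$ for some ideal $\fa$. In the same way,
$\alpha' = (x' + \sqrt d)/2$ generates the $N$-th power of an ideal $\fa'$. The
classes of $\fa$ and $\fa'$ define a homomorphism $(\ZZ/N)^2 \to \Cl(K)$.

If this were not injective, then $(\fa^i\fa'^j)^{N/q}$ would be principal for
some $i, j \geq 0$ which are not both divisible by $q$. We would then have
$\alpha^i\alpha'^j = \pm\gamma^q$ with $\gamma \in \OO_K$. Since
$d \equiv x^2 \not\equiv 0 \pmod{s_1}$, there is a prime of $K$ with residue field
$\FF_{s_1}$ modulo which $\sqrt d \equiv x$. Modulo this prime, we have
$$
\alpha \equiv x \equiv 2^N - 1, \qquad
\alpha' \equiv (x + x')/2 \equiv 2^N.
$$
Both $2^N$ and $-1$ are $q$-th powers in $\FF_{s_1}^\times$, whereas $2^N - 1$ is
not. Hence $q$ divides $i$. By symmetry, the prime $s_2$ shows that $q$ divides
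$j$, which is a contradiction.
\end{proof}

\end{document}
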